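\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{num}[theorem]{}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\PP}{\mathbb P}\newcommand{\BB}{\mathbb B}\newcommand{\ovk}{\overline K}
\newcommand{\so}{\mathscr O}\newcommand{\sd}{\mathscr D}\newcommand{\sg}{\mathscr G}
\newcommand{\sP}{\mathscr P}\newcommand{\sL}{\mathscr L}\newcommand{\sh}{\mathscr H}
\newcommand{\sB}{\mathscr B}\newcommand{\sq}{\mathscr Q}\newcommand{\sx}{\mathscr X}
\newcommand{\sz}{\mathscr Z}\newcommand{\bj}{\mathbf j}\newcommand{\be}{\mathbf e}
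\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\cl}{cl}

\begin{document}
\title[On $p$-adic Galois representations of geometric origin]{On $p$-adic Galois representations of geometric origin: the case of scalar Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $V$ be a crystalline representation of an unramified $p$-adic field on which some power of Frobenius is a scalar. We prove that $V$ is a subquotient of the \'etale cohomology of an algebraic variety if and only if this scalar is a Weil number, provided that $p\geq 8h+15$, where $h$ is the spread of the Hodge--Tate weights. There is no condition on the dimension or on the Hodge filtration. In particular, all the unramified points of basic period domains come from geometry, also when Griffiths transversality allows the filtration no motion. For these representations this answers a question raised by D\'eglise and Nizio{\l}.
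\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In \cite{FM}, Fontaine and Mazur proposed a description of the $p$-adic Galois representations of a number field that occur in the cohomology of algebraic varieties. This paper concerns the same problem over a finite extension $K$ of $\Qp$. D\'eglise and Nizio{\l} \cite[5.3]{DN} attached to motives and to syntomic modules over $K$ the categories
$$\Rep_{gm}(G_K),\quad \Rep_{Ngm}(G_K),\quad \Rep_c(G_K)$$
of geometric, Nori's geometric, and constructible representations. They noted that eigenvalues of Frobenius should keep these categories from exhausting the potentially semistable representations, and that no description of them by filtered $(\phi,N,G_K)$-modules had even been conjectured. The main question is whether geometry also constrains the Hodge filtration. We will show that, for scalar Frobenius, it does not.

Let $E$ be a finite extension of $\Qp$. We say that an $E$-linear representation of $G_K$ is \emph{of geometric origin} if it is a subquotient of a finite sum of representations $H^i_{\text{\'et}}(Z_{\ovk},E(r))$, for varieties $Z$ over $K$.

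\begin{thm*}[Theorem \ref{main}]
Let $K/\Qp$ be finite and unramified. Let $V$ be a crystalline $E$-representation of $G_K$ whose Hodge--Tate weights lie in an interval of length $h$, and assume that $p\geq 8h+15$. Suppose that $\phi^r$ acts on $D_{\rm cr}(V)$ by a scalar $\alpha\in E$, for some positive multiple $r$ of $[K:\Qp]$. Then $V$ is of geometric origin if and only if $\alpha$ is a Weil $p^r$-number.
\end{thm*}

For instance, take $K=\Qp$, $p\geq47$, and $\phi=p^2\operatorname{diag}(1,\zeta_3,\zeta_3^2)$. The admissible filtrations with weights $0,2,4$ depend, up to isomorphism, on one parameter. By Griffiths transversality a filtration with these weights is horizontal in any family, so no period map moves the parameter. Nevertheless every one of these representations is of geometric origin.

For weights $0$ and $1$ the problem is governed by Honda--Tate theory and by the deformation theory of $p$-divisible groups. In this way Volkov \cite{Vo} characterized the Tate modules of abelian varieties over $\Qp$ with tame potential good reduction. In higher weight, automorphic forms give Zariski density statements, as in \cite{HS}, but they produce only countably many representations. We know of no published result realizing all the filtrations of a given type beyond the cases obtained from abelian varieties.

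We find $V$ in $H^1(C_{\ovk},L)$, where $L$ is a fixed hypergeometric local system and $C$ is a curve glued from many copies of a projective line. An extension of $V$ by $L$ is described locally by an Eichler integral, and gluing extensions becomes a system of linear equations (Section \ref{s2}). On one line this system is overdetermined. We show that it can be solved on an infinite tree of lines, by passing the obstruction from each line to its neighbours (Section \ref{s3}). Admissibility of $V$ is exactly what keeps the solution bounded. Bounded solutions yield arbitrarily good approximate solutions on finite graphs. We remove the remaining error by opening further, very small, nodes (Sections \ref{s4} and \ref{s5}). Each node brings one parameter and many new equations. The new equations become uniquely solvable once $V$ is replaced by a suitable semistable extension of $V$ by characters. This is why we obtain subquotients.

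Several ideas are borrowed. The Frobenius structure of a hypergeometric equation is Dwork's (see \cite{Ke2}). Our local classes are a relative form of the Bloch--Kato exponential \cite{BK}. The passage from a tree to finite graphs is a counting argument of the kind used by Leighton \cite{Le}, and killing obstructions by adding nodes is familiar from \cite{GHS}. From relative $p$-adic Hodge theory we use the comparison theorem of Faltings \cite{Fa0}, \cite{Fa1} and the period sheaves of \cite{DLLZ}.

\subsubsection{Notation}
We normalize $\ord(p)=1$. Fontaine's functors are covariant and \emph{weights} are the jumps of the filtration, so $\Qp(-1)$ has weight $1$. We write $D(\cdot)$ for $D_{\rm st}(\cdot)$. A \emph{Weil $q$-number} is an algebraic number, integral over $\Z[1/p]$, all of whose complex conjugates have absolute value $q^{k/2}$, for one $k\in\Z$.

Until Section \ref{s52} we fix an odd integer $n\geq3$, a prime $p\geq4n+3$, and an integer $f\geq1$. We put $q=p^{2f}$, $\nu=p^f+1$, and $K=\Q_q$, with Frobenius $\sigma$. The field $E$, with ring of integers $\so$, contains $K$ and $p^{1/15}$. The embeddings $K\to E$ are $\tau_j=\tau_0\sigma^{-j}$, $j\in\Z/2f$, and $x_j:=\tau_j(x)$ for $x\in K$. A $K\otimes E$-linear object is a family of $E$-linear objects indexed by $j$, and Frobenius raises $j$ by one. We often omit this index. We also fix a crystalline representation $V$ such that
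\begin{equation}\label{star}
\text{the weights of $V$ lie in $[1,n-1]$, and $\phi^{2f}=-p^{nf}$ on $D(V)$.}
\end{equation}

\section{A hypergeometric local system}\label{s2}
\subsection{Definition}
\begin{num}
Let $U=\PP^1\setminus\{0,1,\infty\}$, with coordinate $z$, and put $\theta=z\,d/dz$. Let $T$ be the projective line with coordinate $w$, where $w^\nu=z$. Let $T^\circ\subset T$ be the preimage of $U$, and let $X\to T$ be the Fermat curve $w^\nu+w'^\nu=1$.

Let $\beta_j$ be the fractional part of $p^j(1/2+1/\nu)$. Then $0<|\beta_j-1/2|<1/p$ as a real number, and $2\beta_j\equiv-1,1$ or $3$ modulo $p$. Hence
\begin{equation}\label{unit}
\beta_j+k\in\Z_p^\times\qquad\text{for }-2n\leq k\leq 2n-1 .
\end{equation}
We will use the operators
\begin{equation}\label{contig}
\sd_j=\theta^n-z(\theta+\beta_j)^n,\qquad \sd_jz^t=t^nz^t-(t+\beta_j)^nz^{t+1}.
\end{equation}
The monodromy of $\sd_j$ at $0$ is a single unipotent Jordan block. Its exponents at $1$ are $0,\dots,n-2$ and $n-1-n\beta_j\notin\frac12\Z$. By \cite[Thm 6.5]{BH}, its differential Galois group contains $\SL_n$.

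Let $\mathscr K$ be the rank one $E$-local system on $U$, split by $w'^\nu=1-z$, whose de Rham realization at $\tau_j$ is generated by $(1-z)^{\beta_j}$. Let $\pi:U^n\to\mathbb G_m$ be the product map, and put
$$L:=R^{n-1}\pi_*(\mathscr K^{\boxtimes n})|_U .$$
By \cite[5.3.1, 8.4.2]{Ka}, the other direct images vanish on $U$, and $L$ is lisse of rank $n$ and pure of weight $n-1$. Its de Rham realization $\sL$ is generated by the class $\omega$ defined by
$$\omega\wedge\frac{dz}z=\prod_{i=1}^n(1-z_i)^{\beta}\frac{dz_i}{z_i(1-z_i)},$$
and $\omega$ is annihilated by the adjoint of $\sd$. We keep the names $L$, $\sL$ for pullbacks.
\end{num}

\begin{num}\label{assoc}
Write $z_i=u_i/u_{i-1}$. After a blow-up in centres smooth over $U$, the map $\pi$ is compactified by the forgetful map $\overline M_{0,n+3}\to\overline M_{0,4}$ that retains the points $0,\infty,u_0,u_n$. Extracting $\nu$-th roots of $z_i$, $1-z_i$, $1-z$ is Kummer \'etale over $\so_K$. So on $X$ the sheaf $L$ is a direct summand of a higher direct image under a proper log smooth map of $\so_K$-schemes. By \cite[Thm 6.3]{Fa0} (see also \cite{Fa1}) it is \emph{associated} to a filtered log $F$-isocrystal on $X$: there is an isomorphism $L\otimes\BB_{\rm cr}\simeq\sL(\BB_{\rm cr})$ respecting Frobenius and filtrations. The underlying log connection is the extension of $\sL$ with nilpotent residues.

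The form $w\,\omega\wedge dz/z$ is holomorphic on $X^n$, so $\omega\in\Fil^{n-1}$. The monodromy at $0$ forces all Hodge numbers to be $1$. Thus $\Fil^a\sL$ is spanned over $U$ by $\omega,\dots,\theta^{n-1-a}\omega$. Lagrange's identity provides a differential operator $\bj$ from functions to sections of $\sL$ such that
$$\nabla\bj(y)=(\sd y)\,\omega\,dz/z .$$
To give $\bj(y)$ modulo $\Fil^a$ is to give the derivatives of $y$ of order $<a$. So horizontal sections are solutions of $\sd y=0$, and the Hodge filtration at a point is the filtration by order of vanishing.

Up to logarithms, the periods of $\omega$ are bounded at $0$ and $1$, and are $O(z^{\beta-1})$ at $\infty$. Hence $F\omega\,dz/z$ is a section of $\Fil^{n-1}\sL\otimes\Omega^1_X(\log)$ above any finite point of $T$ where $F$ is holomorphic, and above $\infty$ if $F=O(z^{1-\beta})$.
\end{num}

\subsection{The Frobenius structure}
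Let $\Gamma_p$ be Morita's gamma function. For $0\leq k<p$ put
$$G_k(t)=\Big(\frac{\Gamma_p(pt+\beta_{j+1})}{\Gamma_p(pt)}\prod_{i=0}^{k-1}\frac{pt+i+\beta_{j+1}}{pt+i+1}\Big)^n=\sum_{l\geq0} g_{k,l}t^l\in\Z_p[[t]] .$$
For $x\in\Z_p$ the function $\Gamma_p(x+y)$ is analytic and of absolute value $1$ on the disc $\ord y>1/p+1/(p-1)$ \cite[VII.2]{Ro}. Since $\ord g_{k,l}$ is an integer, we get
\begin{equation}\label{gl}
\ord g_{k,l}\geq l/2,\qquad \ord g_{k,l}\geq\min(l,n).
\end{equation}
Define operators from functions at $\tau_j$ to functions at $\tau_{j+1}$ by
$$(\sg y)(w)=\sum_{k=0}^{p-1}z^k\,(G_k(\theta)y)(w^p),\qquad (\sg'y)(w)=p^n\,(G_0(\theta)y)(w^p).$$
Then $\sd\sg=\sg'\sd$. Indeed, on $z^t$ the left side telescopes, and what remains is the identity $(pt+p-1+\beta_{j+1})^nG_{p-1}(t)=p^n(t+\beta_j)^nG_0(t+1)$, which follows from the functional equation of $\Gamma_p$.

Fix $i\in\Z/2f$ and $1\leq m\leq2n$. For $0\leq l<f$, with $t=mp^l/\nu$, put
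$$\eta_{i+l}=z^{t},\quad \epsilon_{i+l}=n;\qquad \eta_{i+f+l}=t^nz^{-t},\quad\epsilon_{i+f+l}=0 .$$

\begin{lemma}\label{words}
There are units $u_j$ and Laurent polynomials $r_j\in\so[w^{\pm1}]$ such that
$$\sg'\eta_j=p^{\epsilon_j}u_j(\eta_{j+1}-\sd r_{j+1}).$$
Moreover, $r_i$ is $w^{-mp^f}$ times a polynomial in $z$ of degree $m-1$ with unit coefficients.
\end{lemma}
\begin{proof}
We have $\sg'z^t=p^nG_0(t)z^{pt}$ and $G_0(t)$ is a unit. So we can take $r_j=0$ for $j\neq i,i+f$. Put $s=m/\nu$, so that $s\equiv m\pmod p$ and $p^fs=m-s$.

At $i+f$ we have to pass from $z^{m-s}$ to $z^{-s}$. Apply \eqref{contig} with $t=-s,\dots,m-1-s$. All these $t$ and $t+\beta$ are units, by \eqref{unit}.

At $i$ we have to pass from $t_0^nz^{t_0}$ to $z^{s}$, where $t_l=s-m+l\equiv l$. Put $c_0=1$ and $c_{l+1}=c_l\,((t_l+\beta)/t_{l+1})^n$. These are units, and
$$\sd\sum_{l<m}c_lz^{t_l}=t_0^nz^{t_0}-c_{m-1}(t_{m-1}+\beta)^nz^s.\qedhere$$
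\end{proof}

\begin{proposition}\label{frob}
After rescaling $\omega$, and multiplying $\sg,\sg'$ at one index by a unit, the Frobenius of $\sL$ for the lift $w\mapsto w^p$ acts on solutions by $\sg$. With this normalization $\prod_jp^{\epsilon_j}u_j=-p^{nf}$ for all $(i,m)$.
\end{proposition}
\begin{proof}
Let $F\in\so[w^{\pm1}]$. On solutions of $\sd y=F$, the derivative $\theta^ly$ is an affine function of $y,\dots,\theta^{n-1}y$. Its coefficients lie in $\so[w^{\pm1},(1-z)^{-1}]$ and have poles of order $O(l)$. By \eqref{gl}, $\sg$ therefore defines an overconvergent horizontal map from the Frobenius pullback of this system to the system $\sd y=\sg'F$. For $F=0$ this map is nonzero at $w=0$. An irreducible equation of this kind has at most one Frobenius structure up to scalars \cite[2.3]{Ke2}. Rescaling $\omega$ makes all these scalars but one equal to $1$. Call the last one $c$.

The class of $\eta_i\,\omega\,dz/z$ in $H^1(T^\circ,\sL)$ is not zero. Indeed, if $\sd y=\eta_i$ then $y$ has no pole at $z=1$, as there is no negative integer exponent there, and \eqref{contig} excludes Laurent polynomials. This class is a product of $n$ classes in $H^1(X)$. The curve $X$ is the Hermitian curve, whose $q$-Frobenius is $-p^f$ on $H^1$. Hence $c\prod_jp^{\epsilon_j}u_j=(-p^f)^n$, and $c$ is a unit.
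\end{proof}

\begin{num}\label{cusp}
On the residue disc of $w=0$ the residue of $\sL$ is regular nilpotent, and Frobenius acts on its kernel by a unit. Choose a point $w_0\neq0$ in $p\so_K$ and a small closed disc $\Delta$ around it. The space $H$ of solutions of $\sd$ on $\Delta$ is $D(L_{w_0})$. We identify the components of $H$, and of any other $(\phi,N)$-module, by means of $\phi^j$, $0\leq j<2f$. Then $H$ has a basis $\ell_0,\dots,\ell_{n-1}$ with
$$N\ell_a=\ell_{a-1},\qquad\phi^{2f}\ell_a=c_Hq^a\ell_a,\qquad c_H\in\so^\times .$$
As $n$ is odd, no $c_Hq^a$, $a\in\Z$, equals $-p^{nf}$. We choose $\Delta$ so that the Wronskians of $\ell_0,\dots,\ell_a$ have no zero on it. Then at each point of $\Delta$ the Hodge flags are opposite to the flag $\langle\ell_0,\dots,\ell_a\rangle$. Let $\Delta'$ be the concentric disc whose radius is $|p|$ times that of $\Delta$.

We call the elements of $\Pi=\mu_{q-1}\setminus\mu_\nu\subset T^\circ(K)$ \emph{ports}. At a port $\zeta$ we use the coordinate $\xi=w/\zeta-1$ and the disc $\Delta_\zeta=\{\ord\xi\geq1/3\}$.
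\end{num}

\subsection{\'Etale classes of Eichler integrals}
\begin{num}
For a family $y$ of linear maps from the $D(V)_j$ to functions, put $\sP y=\sg\circ y\circ\phi^{-1}$ and $\sP'y=\sg'\circ y\circ\phi^{-1}$. An \emph{equivariant form} is a family $F$ of linear maps $D(V)_j\to E[w^{\pm1}]$ such that $(1-\sP')F=\sd r$ for another such family $r=r(F)$, which is then unique. It defines an extension $\mathscr E_F$ of $D(V)$ by $\sL$ of overconvergent $F$-isocrystals on $T^\circ$. The horizontal splittings of $\mathscr E_F$ are the solutions of $\sd Y=F$, and those that commute with Frobenius satisfy $(1-\sP)Y=r$.

Over $\Delta_\zeta$ there is exactly one equivariant splitting $Y_\zeta(F)$, since $L$ is pure of weight $n-1$ and $-p^{nf}$ has weight $n$. Over $\Delta$ there is exactly one $(\phi,N)$-equivariant splitting $Y_\Delta(F)$, by \ref{cusp}. These are the \emph{Eichler integrals} of $F$.

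Let $P$ be a semistable representation with weights in $[0,n-1]$, equipped with a map to $V$, and put $M=\Hom(P,L)$. Let $Z$ be a smooth affinoid curve, quasi-finite over $T$. A \emph{$P$-function} on $Z$ is a family $y$ of linear maps from the $\Fil^1D(P)_j$ to functions on $Z\otimes_{\tau_j}E$. It is \emph{regular} if $d^ky(e)/dw^k$ is holomorphic on $Z$ whenever $e\in\Fil^a$ and $k<a$. For an expression involving the symbol $\log u$, with $u$ a unit, we differentiate formally and ask the same of the coefficients. We write $H^1(Z,M)$ for the Kummer \'etale cohomology of $Z\times_TX$.
\end{num}

\begin{proposition}\label{classes}
There are the following classes in $H^1(Z,M)$. They are additive, and functorial in $Z$ and $P$.
\begin{enumerate}
\item If $Z$ lies over $T^\circ$, a class $\exp(y)$ for each regular $P$-function $y$. If $\exp(y)=0$ then $\sd y=0$. If $Z$ lies over $\Delta$ then $\exp(\gamma)=0$ for $\gamma\in\Hom_{\phi,N}(D(P),H)$.
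\item If $Z$ lies over $\Delta$, a class $\exp(\delta\log u+y)$ for each regular expression with $\delta\in\Hom_{\phi,N}(D(P),H(-1))$ and $u$ a unit on $Z$. One may use the rule $\log uu'=\log u+\log u'$. If $|u-1|\leq|p|$, one may replace $\log u$ by its power series. For $t\in K^\times$ one may replace $\delta\log t$ by
$$\kappa_t(\delta)=\log_p(t)\,\delta+\ord(t)\,\tilde\delta,$$
where $\delta\mapsto\tilde\delta\in\Hom(D(P),H)$ is a fixed linear map.
\item If $Z\subset T$, a class $\cl(F,\rho)$ for each equivariant form $F$ and each $P$-function $\rho$, with poles allowed at $0$, such that $F+\sd\rho$ is holomorphic on $Z\setminus\{\infty\}$ and is $O(z^{1-\beta})$ at $\infty$. If $Z\subset\Delta_\zeta$ or $Z\subset\Delta$, it equals $\exp(Y_\zeta(F)+\rho)$ or $\exp(Y_\Delta(F)+\rho)$, respectively.
\end{enumerate}
\end{proposition}
\begin{proof}
We work on the pro-Kummer \'etale site. Write $\BB_e=\BB_{\rm cr}^{\phi=1}$, and $\so\BB$ for the log de Rham period sheaf of \cite{DLLZ}. Suppose given an $M\otimes\BB_e$-torsor $\mathscr T$ and an equivariant map $\iota:\mathscr T\to M\otimes\so\BB$ such that $\nabla\iota$ takes values in $\Fil^{-1}\otimes\Omega^1(\log)$. By the filtered Poincar\'e lemma \cite[2.4]{DLLZ}, $\iota$ takes values in $\Fil^0+M\otimes\BB_{\rm dR}$. By the fundamental exact sequence
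$$0\to\Qp\to\BB_e\to\BB_{\rm dR}/\BB^+_{\rm dR}\to0,$$
the sheaf $\iota^{-1}(\Fil^0)$ is then an $M$-torsor. It does not change if a section of $\Fil^0\Hom(D(P),\sL)$ is added to $\iota$. All our classes arise in this way.

(1) Regularity says that $\bj(y)$ defines a holomorphic section of $\Hom(D(P),\sL)/\Fil^0$. Any lift $s$ of it has $\nabla s\in\Fil^{-1}\otimes\Omega^1$. Take the trivial torsor and $\iota(m)=m+s$. A trivialization of $\iota^{-1}(\Fil^0)$ is a global section $m$ of $M\otimes\BB_e$ with $m+s\in\Fil^0$. Such an $m$ is a horizontal section of $\Hom(D(P),\sL)$, so $\sd y=0$. Over $\Delta$ the isocrystal is constant, so $L\otimes\BB_{\rm st}=H\otimes\BB_{\rm st}$. Thus $\gamma$ is a global section of $M\otimes\BB_e$.

(2) We regard $\delta$ as a map $\Qp(1)\to M\otimes\BB_e$ and push out along it the torsor of systems $u^\flat$ of $p$-power roots of $u$. Put $\iota(u^\flat)=\delta\log(u/[u^\flat])+s$, where $s$ lifts the part of $\bj(\delta\log u+y)$ that does not involve $\log u$. If $|u-1|\leq|p|$ then $\log[u^\flat]\in\BB_{\rm cr}^{\phi=p}$, and $\delta\log[u^\flat]$ trivializes $\mathscr T$. For $u=t$ we use instead $\delta\log[t^\flat]+\ord(t)\tilde\delta$, where $\tilde\delta\in\Hom_\phi(D(P),H)$ is chosen so that this sum is killed by $N$. That is, $N\tilde\delta-\tilde\delta N=\pm\delta$. We use this last rule only for the representation $P$ of \ref{defP}, where the existence of $\tilde\delta$ is checked.

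(3) On $X$ the extension $\mathscr E_F$ has unipotent local monodromy, so it extends to a log $F$-isocrystal with nilpotent residues \cite[Thm 6.4.5]{Ke1}. By \ref{assoc}, $\mathscr E_F(\BB_{\rm cr})$ is an extension of $V\otimes\BB_{\rm cr}$ by $L\otimes\BB_{\rm cr}$. Let $\mathscr T$ be the torsor of its Frobenius splittings over $P$. The connection $\mathscr E_F$ has a tautological splitting $s_0$ with $\nabla s_0=F\omega\,dz/z$. Put $s=s_0+\bj(\rho)$ on $\Fil^1D(P)$. Then $\nabla s=(F+\sd\rho)\omega\,dz/z$ is logarithmic and lies in $\Fil^{n-1}$. As the residues are nilpotent, $s$ has no poles. Extend $s$ to a holomorphic splitting on $D(P)$, and let $\iota$ be the difference between $s$ and a given Frobenius splitting. Over $\Delta_\zeta$ and $\Delta$ the isocrystal is constant and $s_0-\bj(Y)$ trivializes $\mathscr T$, where $Y$ is the Eichler integral. This gives the last assertion.
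\end{proof}

\section{Gluing along a tree}\label{s3}
\subsection{A lattice of equivariant forms}
By Laffaille's theorem \cite[Thm 3.2]{La}, admissibility of $D(V)$ gives a lattice $\Lambda$ with
$$\phi\Big(\sum_ap^{-a}\Fil^a\Lambda_j\Big)=\Lambda_{j+1}.$$
A sum of such lattices is another one, so we may take $\Lambda$ stable under $\so$. Choose a basis of each $\Lambda_j$ adapted to the filtration. Below, $e$ is a basis vector and $a=a(e)$ is its weight. By \eqref{star}, $p\Lambda\supset\phi\Lambda\supset p^{n-1}\Lambda$.

Let $(i,m)$ be as in Lemma \ref{words} and let $\lambda\in\Lambda_i^\vee$. Define linear forms $\lambda_j$ on $D(V)_j$ by $\lambda_i=\lambda$ and $\lambda_{j+1}\circ\phi=p^{\epsilon_j}u_j\lambda_j$. This is consistent around $\Z/2f$, by \eqref{star} and Proposition \ref{frob}. Then $F=(\lambda_j\otimes\eta_j)_j$ is an equivariant form, with $r(F)=(\lambda_j\otimes r_j)_j$. Going forward from $i$ to $i+f$, and backward from $i$ to $i-f$, we find
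\begin{equation}\label{decay}
\lambda_j\in p\Lambda_j^\vee\ \text{ if }j\neq i,\qquad \lambda_j(e)\in p^{a}\so\ \text{ if }\epsilon_j=0 .
\end{equation}
Let $\Phi$ be the finitely generated $\so$-module spanned by all these forms.

For $F\in\Phi$, define $\rho_0(F)$ by replacing each monomial $t^nz^{-t}$, $t>0$, of $F$ by $z^{-t}$ and discarding the other monomials. By \eqref{contig}, $F+\sd\rho_0(F)$ is holomorphic at $0$. By \eqref{decay},
\begin{equation}\label{rho0}
\rho_0(F)(e)\in p^aw^{-1}\so[w^{-1}].
\end{equation}
Also $F=O(z^{1-\beta})$ at $\infty$, because $2n/p<1/2-1/p$.

At a port $\zeta$ put
$$\sh_a=\Big\{\sum_{k\geq0}c_k\xi^k/k!\ :\ \ord c_k\geq\max(a-k,0)\Big\}.$$
Equivalently, $\ord(\theta^ky)(\zeta)\geq\max(a-k,0)$ for all $k$. Let $\sh$ be the module of $V$-functions with $y(e)\in\sh_{a}$ for all $e$. We call $y$ \emph{integral} if $y(\Lambda)\subset\sh_0$. From \eqref{gl} we get $\sg\sh_a\subset p^a\sh_0$ for $a\leq n$. Since the vectors $\phi(e)/p^a$ form a basis of $\Lambda$, the function $\sP y$ is integral for $y\in\sh$.

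\begin{proposition}\label{jets}
For every $y\in\sh$ there is an $F\in\Phi$ such that $Y_\zeta(F)\in\sh$ and $Y_\zeta(F)\equiv y\pmod{\xi^{2n}}$.
\end{proposition}
\begin{proof}
For $F\in\Phi$ write $Y_\zeta(F)=Y'+Y''$, where $\sd Y'=0$ and $Y''\equiv0\pmod{\xi^n}$. The leading coefficient $1-z$ of $\sd$ is a unit at $\zeta$, so $Y''(\Lambda)\subset\sh_n$. Hence $p^{-1}\sP Y''$ is integral. So is $p^{-1}\sP'F$. It follows that the linear map
$$J(F)=\big((1-\sP)Y',\,F\big)\bmod\xi^n$$
takes values in $(\Lambda^\vee[\xi]/\xi^n)^2$, and that $J(F)\equiv(r(F),\sd r(F))$ modulo $p$. The latter pair is equivalent to the datum of $r(F)$ modulo $(p,\xi^{2n})$.

For a generator of $\Phi$ we have $r(F)\equiv\lambda\otimes r_i\pmod p$, by \eqref{decay}. The function $w^{-mp^f}$ is constant modulo $(p,\xi^{2n})$. By Lemma \ref{words}, the $r_i$ for $1\leq m\leq 2n$ therefore form a basis modulo $(p,\xi^{2n})$. So $J$ is surjective.

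Let $y'$ be the solution of $\sd$ congruent to $y$ modulo $\xi^n$. It lies in $\sh$, so $(1-\sP)y'$ is integral. Choose $F$ with $J(F)=((1-\sP)y',\sd y)$. As $1-\sP$ is injective on solutions, $Y'=y'$. Then $Y_\zeta(F)\equiv y\pmod{\xi^{2n}}$. Finally $Y_\zeta(F)=y'+Y''\in\sh$.
\end{proof}

\subsection{Nodes at the ports}
\begin{num}\label{node}
Let $\{|\xi|\leq\varrho\}$ be a disc in $T^\circ$ and let $t\in K$ with $0<|t|<\varrho^2$. The annulus
$$A_t=\{uu'=t,\ |u|,|u'|\leq\varrho\}$$
is a double cover of the disc via $\xi=u+u'$. Each of its two boundary circles maps isomorphically to the circle $|\xi|=\varrho$. Given two copies of $T$, we can remove the open disc from both and insert $A_t$. We call this a \emph{node with parameter $t$}. Put $\varpi=u-u'$. It equals $\xi(1-4t/\xi^2)^{1/2}$ on the first circle and the negative of this on the second. Subscripts $+$ and $-$ will denote the holomorphic part and the polar part of a Laurent series on the first circle.

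At a port we use the disc $\Delta_\zeta$ and $t=p$. Every function $d$ on $\Delta_\zeta$ can be written uniquely as
$$d=Q(d)+(\varpi^{2a-1}B)_+ ,$$
with $B$ holomorphic on $\Delta_\zeta$ and $Q(d)$ a polynomial of degree $\leq2a-2$. Put $R(d)=\frac12(\varpi^{2a-1}B)_-$. The operators $Q$ and $R$ are bounded. We apply them to a $P$-function componentwise, in a basis adapted to the filtration, with $a$ the weight of the basis vector.

Let $y,y'$ be $P$-functions on $\Delta_\zeta$ and $d=y-y'$. If $Q(d)=0$, then $\frac12(y+y'+\varpi^{2a-1}B)$ is a regular $P$-function on $A_p$. Its boundary values are $y+R(d)$ and $y'-R(d)$.
\end{num}

Let $\sq_a$ be the module of polynomials of degree $\leq2a-2$ in $\sh_a$, and put
$$\sB_a=\Big\{\sum_{l\geq1}b_l\xi^{-l}\ :\ \ord b_l\geq a+\tfrac25(l-1)\Big\}.$$
This is a compact set of functions on $\{\ord\xi\leq1/3\}$. Define $\sq$ and $\sB$ componentwise, like $\sh$.

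\begin{lemma}\label{est}
Let $1\leq a\leq n-1$.
\begin{enumerate}
\item $(\varpi^{2a-1})_+\in\sh_a$, and $\frac12(\varpi^{2a-1})_-\equiv cp^a/\xi\pmod{p^{1/5}\sB_a}$ with $c$ a unit.
\item If $d\in p^a\xi\,\so[[\xi]]$, or if $d\in\sh_a$ is divisible by $\xi^{2n}$, then $Q(d)\in p\sq_a$ and $R(d)\in p^{1/5}\sB_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\varpi^{2a-1}=\sum_k\binom{a-1/2}{k}(-4p)^k\xi^{2a-1-2k}$. The coefficient of $1/\xi$ is $\pm\binom{2a}{a}p^a$, and $2a<p$. This gives (1).

For $i\geq2a-1$, both $Q(\xi^i)$ and $R(\xi^i)$ are $\Z_p$-combinations of the $p^k\xi^{i-2k}$ with $k\geq1$. This settles the first case of (2). For $i\geq2n$ we have $\ord(i!)\leq i/2-n$. So the coefficient of $\xi^l$, $l\in\Z$, in $Q(\xi^i/i!)$ or $R(\xi^i/i!)$ has valuation at least $n-l/2\geq a+1-l/2$. This settles the second case.
\end{proof}

\subsection{Bounded solutions}
\begin{num}\label{eqs}
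Consider a graph in which each vertex has exactly one edge of each colour $\zeta\in\Pi$. A vertex $s$ stands for a copy of $T$, and an edge of colour $\zeta$ stands for a node at $\zeta$. To each vertex attach a datum $(F_s,(b_{s,\zeta})_\zeta)\in\Phi\times\sB^\Pi$, and put
$$\rho_s=\rho_0(F_s)+\sum_\zeta b_{s,\zeta},\qquad y_{s,\zeta}=Y_\zeta(F_s)+\rho_s-b_{s,\zeta}.$$
The function $y_{s,\zeta}$ is holomorphic on $\Delta_\zeta$. Let $o(\rho)$ be the list of the coefficients of $w^{-1},\dots,w^{1-\nu}$ in the expansion of $\rho$ at $\infty$. The \emph{gluing equations} are
\begin{equation}\label{glue}
o(\rho_s)=0,\qquad Q(d)=0,\qquad b_{s,\zeta}-R(d)=0,\qquad b_{s',\zeta}+R(d)=0 ,
\end{equation}
for all vertices $s$ and all edges $ss'$ of colour $\zeta$, where $d=y_{s,\zeta}-y_{s',\zeta}$. The first equation makes $\sd\rho_s$ bounded at $\infty$, so that $\cl(F_s,\rho_s)$ is defined outside the open discs at the ports. By \ref{node}, the other equations say that these classes extend over the nodes.
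\end{num}

\begin{proposition}\label{tree}
Let the graph be a tree with a root $s_0$. For each $e$ let $\psi(e)\in p^a\so[w]$ be given. Then \eqref{glue} has a solution with $F_{s_0}=0$ and $\rho_{s_0}\equiv\psi\pmod{w^{n+1}}$.
\end{proposition}
\begin{proof}
Orient the edges away from the root. Allow arbitrary right-hand sides in \eqref{glue}: $o_s^*$ with entries in $p^a\so$, then $Q^*\in\sq$ for each edge, and $b^*_{s,\zeta}\in\sB$. We will solve these equations, and the condition at the root, modulo $p^{1/5}$. The proposition then follows by linearity and successive approximation.

Put $b_{s,\zeta}=b^*_{s,\zeta}+c_{s,\zeta}/\xi$, where the $c_{s,\zeta}(e)\in p^a\so$ take opposite values at the two ends of an edge. We construct them and the $F_s$ by induction on the distance from the root. Suppose that $F_s$ is known, and also $c_{s,\zeta_0}$ for the edge $\zeta_0$ leading back to the root. Choose the other $c_{s,\zeta}$ so that
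$$o(\rho_s)=o_s^*,\qquad(\rho_s-b_{s,\zeta_0})(\zeta_0)=0 .$$
At the root, replace the second condition by $\rho_{s_0}\equiv\psi\pmod{w^{n+1}}$. For each $e$ these are at most $\nu+n$ linear equations. Their constant terms lie in $p^a\so$, by \eqref{rho0}. They are independent over the residue field, by Riemann--Roch on $\PP^1$, since $|\Pi|-1\geq\nu+n$. So they can be solved.

Now let $ss'$ be an outgoing edge, of colour $\zeta$. Write $c_{s,\zeta}(e)=c'(e)\,cp^a$, with $c$ as in Lemma \ref{est}(1). By Proposition \ref{jets} there is an $F\in\Phi$ with $Y_\zeta(F)\in\sh$ and
$$Y_\zeta(F)\equiv Q^*+c'(\varpi^{2a-1})_+-(\rho_s-b_{s,\zeta})(\zeta)\pmod{\xi^{2n}}.$$
Put $F_{s'}=F_s-F$. After the choices at $s'$ have been made, $d$ is the sum of $Q^*+c'(\varpi^{2a-1})_+$ and of terms covered by Lemma \ref{est}(2). Hence $Q(d)\equiv Q^*$ and $R(d)\equiv c_{s,\zeta}/\xi$ modulo $p^{1/5}$, as wanted.
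\end{proof}

Let $\sx\subset\Phi\times\sB^\Pi$ be the $\so$-module of data that occur at a vertex in some solution of \eqref{glue} on the tree. It does not depend on the vertex. For $\chi=(F,b)\in\sx$, let $y_\chi=Y_\Delta(F)+\rho_0(F)+\sum_\zeta b_\zeta$, a $V$-function on $\Delta$.

\begin{corollary}\label{span}
At each $x\in\Delta(K)$, the jets of order $n$ of the $y_\chi$, $\chi\in\sx$, span the $E$-vector space of all such jets of $V$-functions.
\end{corollary}
\begin{proof}
Take $\psi$ equal to $p^aw^i$, $0\leq i\leq n$, on one basis vector and zero on the others. Evaluate $(w\,d/dw)^l$, $0\leq l\leq n$, at $x$. Divide the rows by the corresponding $p^a$ and the columns by $x^i$. Modulo $p$ we get a block diagonal matrix with invertible Vandermonde blocks $(i^l)$.
\end{proof}

\section{Small nodes}\label{s4}
\subsection{A semistable extension of $V$}
\begin{num}\label{defP}
As in \ref{cusp}, we view $D(V)$ as one vector space $D$ with filtrations $\Fil_j$. For each $j$ choose a grading of $D$ that splits $\Fil_j$. We define spaces $W_a$ of degree $a\geq0$ by descending induction. Put $W_a=0$ for $a\geq n-1$, and
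$$W_a=W_{a+1}\oplus\bigoplus_jG_j^{a+1},$$
where $G_j^{a+1}$ is the part of degree $\geq a+1$ of $D\oplus\bigoplus_{b>a}W_b$ for the $j$-th grading. Let $N:W_{a+1}\to W_a$ and $\iota_{a,j}:G^{a+1}_j\to W_a$ be the inclusions. On $D\oplus\bigoplus_aW_a$ let $\phi^{2f}$ act on $W_a$ by $c_Hq^a$, and let $N$ kill $D$ and $W_0$. Let $\Fil_j^a$ be spanned by the vectors $x+\sum_{b<\deg x}\iota_{b,j}(x)$, for $x$ homogeneous of degree $\geq a$.

This is a filtered $(\phi,N)$-module. It is a successive extension of $D(V)$ by admissible modules of rank one, so it is admissible. By \cite{CF} it is $D(P)$ for a semistable representation $P$ with a surjection $P\to V$. Write $\bar e$ for the image of $e\in D(P)$ in $D$, and $\pr_a$ for the projection to $W_a$. By construction,
\begin{equation}\label{free}
(N,\pr_a):\ W_{a+1}\oplus\bigoplus_j\Fil_j^{a+1}D(P)\ \xrightarrow{\ \sim\ }\ W_a .
\end{equation}
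As $N:W_{a+1}\to W_a$ is injective, the equation for $\tilde\delta$ in Proposition \ref{classes}(2) can be solved by descending induction on $a$.

For $\Fil^1_jD(P)$ we choose an adapted basis made of lifts of the basis of $\Lambda_j$ and of vectors in $\bigoplus W_a$. Then composition with $P\to V$ commutes with $Q$ and $R$.
\end{num}

Suppose given, for each $j$, a complete flag $\Fil_j$ of $H$ opposite to $\langle\ell_0,\dots,\ell_a\rangle$. Let $\pi_{a,j}$ be the linear form that kills $\Fil_j^{a+1}$ and $\ell_0,\dots,\ell_{a-1}$ and sends $\ell_a$ to $1$. The numbers $X_{a,b,j}=\pi_{a,j}(\ell_b)$, $b>a$, are free coordinates on the set of such flags.

\begin{lemma}\label{orth}
For $H'=H$ and for $H'=H(-1)$ the natural map
$$\Hom_{\phi,N}(D(P),H')\to\bigoplus_j\Hom(D(P),H')/\Fil_j^0$$
is bijective.
\end{lemma}
\begin{proof}
A map $\gamma$ to $H$ kills $D$. It is given by linear forms $\gamma_a$ on $W_a$ with $\gamma|_{W_a}=\gamma_a\ell_a$ and $\gamma_aN=\gamma_{a+1}$. Its class on the right is given by the linear forms
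$$\pi_{a,j}\gamma=\gamma_a\pr_a+\sum_{b>a}X_{a,b,j}\,\gamma_b\pr_b\qquad\text{on }\Fil_j^{a+1}D(P).$$
By \eqref{free}, these can be prescribed arbitrarily, and they determine the $\gamma_a$ by descending induction. The case of $H(-1)$ is the same.
\end{proof}

\subsection{The output of a node}
Let $x\in\Delta'(K)$ and $\xi=w-x$, and let $\Delta_x\subset\Delta'$ be a closed disc around $x$. Let $d$ be a $P$-function on $\Delta_x$. Apply Lemma \ref{orth} to the Hodge flags at $x$. It gives a unique $\gamma\in\Hom_{\phi,N}(D(P),H)$ such that
$$(d_j+\gamma)(e)=[e]_{a,j}\,\xi^a+O(\xi^{a+1})\qquad\text{for }e\in\Fil_j^a,\ a\geq1,$$
for some numbers $[e]_{a,j}$. For $t\in K$ it also gives a unique $\delta\in\Hom_{\phi,N}(D(P),H(-1))$ such that
\begin{equation}\label{first}
\delta(e)\equiv-a(a-1)\,t_j\,[e]_{a,j}\,\xi^{a-2}\pmod{\xi^{a-1}}\qquad\text{for }e\in\Fil^a_j,\ a\geq2 .
\end{equation}
Put $b(e)=-t_j[e]_{1,j}/\xi$ and $S'_t(d)=(\delta,b)$. This is linear in $t$ and in $d$, and it depends only on the jet of $d$ of order $n-1$ at $x$.

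\begin{proposition}\label{small}
For small $t\in K$ there is a bounded linear operator $S_t:d\mapsto(\delta,b)$, where $\delta\in\Hom_{\phi,N}(D(P),H(-1))$ and $b$ is a polar part on the boundary of $\Delta_x$, with the following properties.
\begin{enumerate}
\item Let $t\neq0$, let $y,y'$ be $P$-functions on $\Delta_x$, and let $(\delta,b)=S_t(y-y')$. Then some class in $H^1(A_t,M)$ restricts on the two boundary circles to $\exp(y+b+\delta\log\xi)$ and $\exp(y'-b-\delta\log\xi)$.
\item $S_0=0$, and $\|(S_t-S'_t)-(S_{t'}-S'_{t'})\|\leq C\max(|t|,|t'|)\,|t-t'|$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $d\log(u/u')=2\,d\xi/\varpi$. The space $\Q[t,\xi]\log(u/u')+\Q[t,\xi]\varpi$ contains primitives in $\xi$ of $1/\varpi$, of $\xi/\varpi$, and of each of its own elements. So it contains elements $I_a,J_a$, homogeneous for $\deg\xi=1$ and $\deg t=2$, whose $a$-th derivatives are $2(a-1)!/\varpi$ and $a!\,\xi/\varpi$. Their derivatives of order $<a$ lie in the same space, so have holomorphic coefficients on $A_t$. On the first circle write
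$$I_a=\delta_I\,(2\log\xi-\log t)+I^\circ,\qquad J_a=\delta_J\,(2\log\xi-\log t)+J^\circ ,$$
with polynomials $\delta_I,\delta_J$ and Laurent series $I^\circ,J^\circ$. Expanding in $t$, we find
$$\delta_I=\xi^{a-1}+O(t),\quad \delta_J=-a(a-1)t\xi^{a-2}+O(t^2),\quad I^\circ=c\,\xi^{a-1}+O(t),\quad J^\circ=\xi^a+c't\xi^{a-2}+O(t^2),$$
for constants $c,c'$. If $a=1$ then $J_1=\varpi$ and $c'=-2$.

We look for $(\phi,N)$-maps $\gamma,\delta$ and, for each basis vector $e$ of weight $a$, for functions $A,B$ on $\Delta_x$ such that
$$A\delta_I+B\delta_J=\delta(e),\qquad (AI^\circ+BJ^\circ)_+=(d+\gamma+\kappa(\delta))(e).$$
For the moment $\kappa$ is an independent parameter, ranging over a bounded set of linear maps. At $t=0$ this system is uniquely solvable, with a uniform bound, for arbitrary inhomogeneous terms. Indeed, by Lemma \ref{orth}, the first equations determine $\delta$ and the $A$, and then the second ones determine $\gamma$ and the $B$. So for small $t$ there is a unique solution, analytic in the $t_j$ and $\kappa$. Put $b(e)=\frac12(AI^\circ+BJ^\circ)_-$. At $t=0$ we have $\delta=0$, $A=0$, and $B(0)=[e]_{a,j}$. The expansions show that $(\delta,b)=S'_t(d)$ up to terms of second order in $t$.

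Now take $\kappa=\kappa_t$. These maps are bounded, and $|\kappa_t-\kappa_{t'}|\leq C|t-t'|/\max(|t|,|t'|)$. This proves (2). For (1), the expression $\frac12(y+y'+AI_a+BJ_a)$ is regular on $A_t$, with logarithmic term $\frac12\delta\log(u/u')$. Its boundary values are $y+b+\delta\log\xi+\gamma/2$ and $y'-b-\delta\log\xi-\gamma/2$. We conclude by Proposition \ref{classes}.
\end{proof}

\subsection{A density theorem}
The first order output \eqref{first} makes sense for abstract data. Take arbitrary flags as in Lemma \ref{orth}, arbitrary numbers $t_j$, and arbitrary linear maps $d_j:D\to H$. Let $\gamma$ be such that all the $d_j+\gamma$ are filtered, and take $[e]_{a,j}$ to be a fixed nonzero multiple of $\pi_{a,j}(d_j+\gamma)(e)$. Write $\delta|_{W_a}=\delta_a\ell_{a-1}$ for $a\geq1$. Then $\delta_aN=\delta_{a+1}$, and for $e\in\Fil_j^{a+1}D(P)$ formula \eqref{first} reads
\begin{equation}\label{rec}
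\delta_a(\pr_ae)=c_{a,j}\,t_j\,[e]_{a+1,j}-\sum_{b>a}X_{a-1,b-1,j}\,\delta_b(\pr_be),
\end{equation}
with nonzero constants $c_{a,j}$. We regard these quantities as polynomials in the independent variables $t_j$, $X_{a,b,j}$, and $d_{a,j}:=\pi_{a,j}d_j\in D^\vee$.

\begin{lemma}\label{indep}
Let $e_{a,j}\in\Fil_j^{a+1}D(P)$, $a\geq1$. If $\sum_{a,j}\delta_a(\pr_ae_{a,j})$ is the zero polynomial, then all the $e_{a,j}$ vanish. Consequently:
\begin{enumerate}
\item if $a\geq1$, $k\in W_a$, and $\delta_a(k)$ is the zero polynomial, then $k=0$;
\item no nonzero linear form on $\Hom_{\phi,N}(D(P),H(-1))$ kills all the $\delta$.
\end{enumerate}
Moreover, $\delta$ does not involve the variables $d_{1,j}$.
\end{lemma}
\begin{proof}
By the proof of Lemma \ref{orth}, $\gamma_a$ and $[\,\cdot\,]_{a,j}$ involve only variables $X$ and $d$ with first index $\geq a$. By \eqref{rec}, $\delta_a$ involves only variables $X$ with first index $\geq a-1$ and variables $d$ with first index $\geq a+1$. This gives the last assertion.

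We show by descending induction on $a$ that there is no nontrivial relation among the terms of index $\geq a$. By \eqref{free}, the induction hypothesis gives (1) for all $b>a$. In a relation, the coefficient of $X_{a-1,b-1,j}$ is $-\delta_b(\pr_be_{a,j})$. So $\pr_be_{a,j}=0$ for $b>a$. Then $\delta_a(\pr_ae_{a,j})$ is a nonzero multiple of $t_jd_{a+1,j}(\bar e_{a,j})$. The variable $d_{a+1,j}$ occurs in no other term, so $\bar e_{a,j}=0$. Thus $e_{a,j}$ lies in $\Fil_j^{a+1}\cap\bigoplus_{b\leq a}W_b=0$. Statements (1) and (2) follow from \eqref{free}.
\end{proof}

Let $\sz$ be the Banach space that is the direct sum of $\Hom_{\phi,N}(D(P),H(-1))$, of the target of $o$ on $P$-functions, and of the spaces of $P$-functions on the discs $\Delta_\zeta$. For $x\in\Delta'(K)$, $t\in K$, and $\chi\in\sx$, let $(\delta,b)=S'_t(y_\chi)$ be the first order output at $x$. Let $b_\Delta$ be the polar part, on the boundary of $\Delta$, of $b+\delta\log\frac{w-x}{w-w_0}$. Put
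$$\Theta_x(t,\chi)=\big(\delta,\ o(b_\Delta),\ (b_\Delta|_{\Delta_\zeta})_\zeta\big)\in\sz .$$

\begin{theorem}\label{dense}
The elements $\Theta_x(t,\chi)$ generate a dense subgroup of $\sz$.
\end{theorem}
\begin{proof}
They generate an $E$-subspace. By Hahn--Banach it suffices to show that a continuous linear form that kills them is zero. Let $\Omega$ be the complement in $T$ of the discs $\Delta_\zeta$. By the residue theorem, such a form is given by a linear form $\mu$ in $\delta$ and by the residue along $\Delta$ of $b_\Delta$ against functions $g_j$ with values in $\Fil^1_jD(P)$. Here $g_j$ is the sum of a polynomial and of polar parts at the ports, so it is meromorphic on $\Omega$. We must prove that $\mu=0$ and $g_j=0$.

Let $\be_j(x)\in H^\vee$ be evaluation of solutions at $x$, at the embedding $\tau_j$. Its derivatives $\be_j^{(i)}(x)$, $i<n$, form a basis of $H^\vee$, which we call the frame at $x$. Put $\Upsilon_j(x)=\int_{w_0}^xg_j\otimes\be_j\,dw\in D(P)\otimes H^\vee$. Our assumption reads
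\begin{equation}\label{ident}
\mu(\delta)=\sum_j\Big(\langle\delta,\Upsilon_j(x_j)\rangle+t_j\,[g_j(x_j)]_{1,j}\Big).
\end{equation}
By Corollary \ref{span}, this holds for arbitrary maps $d_j:D\to H$. A power series in the $\tau_j(x)$ that vanishes on an open subset of $K$ is zero. So \eqref{ident} holds with the $x_j$ and the $t_j$ as independent variables. In it, $\delta$ and $[\,\cdot\,]_{1,j}$ are rational functions of the frames.

\emph{Freeing the frames.} Extend scalars to $\mathbf C_p$. The differential Galois group of $\sd_j$ over the field of meromorphic functions on $\Omega$ still contains $\SL_n$. Indeed, it is the stabilizer of a horizontal line, defined over that field, in a tensor construction. The connection is trivial on a disc strictly larger than $\Delta_\zeta$. So the line extends over $T$, and it is algebraic by GAGA.

Now adjoin to this field the entries of the frame and of $\Upsilon_j$. The Galois group acts affinely on $\Upsilon_j$, and it is an extension of the previous group by a vector group. By Levi's theorem it contains a copy of $\SL_n$, which fixes a point $c_j\in D(P)\otimes H^\vee$. Write
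$$\Upsilon_j-c_j=\sum_{i<n}Z_{j,i}\otimes\be_j^{(i)} .$$
The functions $Z_{j,i}$ and $g_j$ are invariant under this $\SL_n$. Apply these groups, one for each $j$, to \eqref{ident}. We find that the identity remains true if $Z_{j,i}(x_j)$ and $g_j(x_j)$ are kept fixed while the frames are replaced by arbitrary general frames with the same determinants. In particular, Lemma \ref{indep} applies.

\emph{Conclusion.} Add to $\be_j^{(n-1)}$ a multiple of $\be_j^{(l)}$, $l<n-1$. This changes neither $\delta$ nor $[\,\cdot\,]_{1,j}$. Hence all such $\be_j^{(l)}$ kill $\delta(Z_{j,n-1})$. So this vector lies in $\Fil_j^{n-1}H\cap\langle\ell_0,\dots,\ell_{n-2}\rangle=0$. By Lemma \ref{indep}(1), $\pr_aZ_{j,n-1}=0$ for $a\geq1$. Differentiating $\Upsilon_j-c_j$ expresses all the $Z_{j,i}$, and $g_j$, by differential operators applied to $Z_{j,n-1}$. So they too are killed by $\pr_a$, $a\geq1$. Now \eqref{ident} says that a constant linear form in $\delta$ equals a combination, with nonzero coefficients, of the $t_jd_{1,j}(\bar g_j)$. As $\delta$ does not involve $d_{1,j}$, we get $\bar g_j=0$. Thus $g_j$ takes values in $W_0\cap\Fil_j^1=0$. Finally $\mu(\delta)=0$ for all $\delta$, so $\mu=0$ by Lemma \ref{indep}(2).
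\end{proof}

\section{Representations of geometric origin}\label{s5}
\subsection{Construction of the curve}
\begin{theorem}\label{curve}
Let $V$ satisfy \eqref{star}. There is a smooth curve $C$ over $K$, finite over $U$, such that $V$ is a subquotient of $H^1_{\text{\'et}}(C_{\ovk},L)$.
\end{theorem}
\begin{proof}
\emph{Step 1: approximate solutions on finite graphs.} Let $\mathscr U$ be an open subgroup of the profinite group $\Phi\times\sB^\Pi$. Let $\Sigma$ be the image of $\sx$ in the quotient. Fix a colour $\zeta$. The pairs of data at the two ends of an edge of colour $\zeta$, in all solutions on the tree, give a subgroup of $\Sigma\times\Sigma$ that surjects onto both factors. It is a regular bipartite graph, so it contains a perfect matching. These matchings make $\Sigma\times\{\pm\}$ into a finite graph as in \ref{eqs}.

Attach to each vertex $s=(\varsigma,\pm)$ a representative $\chi_s\in\sx$ of $\varsigma$. The error in \eqref{glue} tends to $0$, uniformly, as $\mathscr U$ shrinks. From now on we regard all these data as $P$-functions, and we use supremum norms. \emph{All choices and constants below are independent of $\mathscr U$}, once it is small enough.

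\emph{Step 2: the equations with small nodes.} Take a finite list of pairs $(x^i,\chi^i)\in\Delta'(K)\times\sx$, to be specified in Step 3. For each $i$, each $k\in\{0,1\}$, each $\epsilon\in\mu_{p-1}$, and each sign, choose a point of $\Delta'(K)$ close to $x^i$. Take all these points distinct. Around them choose discs $\Delta_x$ whose radii are at most $|p|$ times their mutual distances.

For each vertex $s=(\varsigma,\pm)$ and each $(i,k,\epsilon)$ introduce a \emph{small node} from $s$ to $s'=(\varsigma+k\chi^i,\mp)$. It sits at the point $x$ chosen for $(i,k,\epsilon,\pm)$ and has its own parameter $t\in K$. At each vertex, each point $x$ is used exactly once. We attach to it a pair $(\delta_{s,x},b_{s,x})$, to be determined.

On the boundary of $\Delta$ put
$$h_s=\sum_x\Big(b_{s,x}+\delta_{s,x}\log\frac{w-x}{w-w_0}\Big).$$
We keep the $F_s$ fixed, let the $b_{s,\zeta}$ vary among all polar parts of $P$-functions, and redefine
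$$\rho_s=\rho_0(F_s)+\sum_\zeta b_{s,\zeta}+(h_s)_- .$$
The function $Y_\Delta(F_s)+\rho_s-h_s$ is holomorphic on $\Delta$. On $\Delta$ minus the interiors of the $\Delta_x$ consider
\begin{equation}\label{inner}
\big(Y_\Delta(F_s)+\rho_s-h_s\big)+\sum_x\big(b_{s,x}+\delta_{s,x}\log(w-x)\big).
\end{equation}
By the rules of Proposition \ref{classes}(2), on the boundary of $\Delta_x$ this equals $y_{s,x}+b_{s,x}+\delta_{s,x}\log(w-x)$, with $y_{s,x}$ holomorphic on $\Delta_x$. For each small node we require
\begin{equation}\label{out}
(\delta_{s,x},b_{s,x})=S_t(y_{s,x}-\epsilon\,y_{s',x}),\qquad(\delta_{s',x},b_{s',x})=-\epsilon^{-1}(\delta_{s,x},b_{s,x}).
\end{equation}
For small parameters, these equations determine all the pairs by contraction.

Let $v$ be the vector formed by the parameters $t$ and by the changes in the $b_{s,\zeta}$. Let $\Psi(v)$ be the list of the left-hand sides of \eqref{glue} and of the sums $\sum_x\delta_{s,x}$. By Proposition \ref{small}(2),
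$$\Psi(v)=\Psi(0)+\Psi_1(v)+\Psi_2(v),$$
where $\Psi_1$ is $\Qp$-linear, $\Psi_2(0)=0$, and $\Psi_2$ has Lipschitz constant $O(\varrho)$ on the ball of radius $\varrho$. A small node contributes to $\Psi_1$ through the following elements of $\sz$:
$$\Theta_x(t,\chi_s-\epsilon\chi_{s'})\ \text{ at }s,\qquad-\epsilon^{-1}\Theta_x(t,\chi_s-\epsilon\chi_{s'})\ \text{ at }s'.$$
They are added to $(\sum_x\delta_{s,x},\,o(\rho_s),\,(y_{s,\zeta})_\zeta)$ at the vertex in question.

\emph{Step 3: solving the equations.} We claim that every target of norm $\leq1$ is a value of $\Psi_1$, up to an error of norm $\leq|p|$, at a vector of bounded norm.

Change the $b_{s,\zeta}$ by the components of the target that correspond to the last two equations of \eqref{glue}. It remains to produce, at each vertex, an element of $\sz$ that does two things. It must cancel the effect of this change on $o(\rho_s)$ and on the $y_{s,\zeta}$. It must also supply the other components of the target; for the component $Q(d)$, we add the prescribed polynomial to $y_{s,\zeta}$ at one end of the edge, which does not affect $R(d)$. Restricting a polar part at one port to the disc of another is a compact operator. So the required elements lie in a fixed compact subset of $\sz$. By Theorem \ref{dense} we can choose the list $(x^i,\chi^i)$ so that each element of this subset is as close as we wish to a sum $\sum_i\Theta_{x^i}(t^i,\chi^i)$, with bounded $t^i$.

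It now suffices to produce $\Theta_{x^i}(t^i,\chi^i)$ at a given vertex $s$ and nothing elsewhere. Give the node $(i,k,\epsilon)$ starting at $s$ the parameter $(-1)^k\epsilon^{-1}t^i/(p-1)$. The sums of $\epsilon^{-1}$ and of $\epsilon^{-2}$ over $\mu_{p-1}$ vanish. So the contributions cancel at the two other ends $s_0',s_1'$, and at $s$ they add up to $\Theta_{x^i}(t^i,\chi_{s'_1}-\chi_{s'_0})$. This holds up to an error that is small when the chosen points are close enough to $x^i$. Since $\chi_{s_1'}-\chi_{s_0'}\equiv\chi^i$ modulo $\mathscr U$, the claim follows.

By iteration, every target $y$ has a preimage under $\Psi_1$ of norm $\leq C\|y\|$. As $\Psi(0)\to0$ when $\mathscr U$ shrinks, Newton's method gives, for small $\mathscr U$, a zero $v$ of $\Psi$ with $\|v\|\leq C\|\Psi(0)\|$.

\emph{Step 4: the curve and the class.} Take a copy of $T$ for each pair $(s,\epsilon')$, $\epsilon'\in\mu_{p-1}$, and give it $\epsilon'$ times the data of $s$. For each edge $ss'$ join $(s,\epsilon')$ to $(s',\epsilon')$ by a node at its port. For each small node with $t\neq0$ join $(s,\epsilon')$ to $(s',\epsilon\epsilon')$ by the annulus $A_t$. A small node with $t=0$ has zero output, and there we leave the discs in place. We obtain a smooth rigid curve that is finite over $T$, hence algebraic. Let $\overline C$ be its pullback to $X$, and let $C\subset\overline C$ be the preimage of $U$.

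The glued curve is covered by affinoids of three kinds, which meet along disjoint circles:
\begin{itemize}
\item the copies of $T$ minus the interiors of $\Delta$ and of the $\Delta_\zeta$, with the classes $\epsilon'\cl(F_s,\rho_s)$;
\item the copies of $\Delta$ minus the interiors of the $\Delta_x$ with $t\neq0$, with the classes defined by \eqref{inner};
\item the annuli, with the classes given by \ref{node} and by Proposition \ref{small}(1).
\end{itemize}
These classes agree on the circles, by \eqref{glue}, by $\sum_x\delta_{s,x}=0$, and by \eqref{out}. So they glue to a Kummer \'etale class $c\in H^1(\overline C,\Hom(P,L))$. By purity \cite[Cor. 6.3.4]{DLLZ0} and comparison with algebraic cohomology, $c$ induces a $G_K$-equivariant map $P\to H^1_{\text{\'et}}(C_{\ovk},L)$. Let $P'$ be its kernel. It remains to show that $P'$ maps to zero in $V$, for then $V$ is a quotient of the image.

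The sheaf $L$ has no geometric invariants on $C$, so $c$ restricts to zero on $P'$. By Proposition \ref{classes}(1), $\sd(Y_\Delta(F_s)+\rho_s)(e)=0$ on the boundary of $\Delta$, for all $s$ and all $e\in\Fil^1D(P')$. Suppose that $\bar e\in D$ has norm $1$ and lies in the image of $D(P')$. Then $\bar e\in D(P')$, because $D$ is an eigenspace of Frobenius. The map $\Fil_j^1D(P)\to D(P)/W_0$ is bijective. Let $e$ be the preimage of $\bar e$; it has bounded norm. By strictness, $e\in\Fil_j^1D(P')$.

By Corollary \ref{span}, there are finitely many $\chi\in\sx$ for which the map $\bar e\mapsto(\sd y_\chi(\bar e))_\chi$ is injective. For $\mathscr U$ small, each of these $y_\chi$ is as close as we wish to $Y_\Delta(F_s)+\rho_s$ for some vertex $s$. This is a contradiction.
\end{proof}

\subsection{The main theorem}\label{s52}
We now drop the standing notation. Being of geometric origin is preserved by tensor products and is insensitive to enlarging $E$. It is also insensitive to replacing $K$ by a finite extension $K'$. Indeed, $V$ embeds in the induction of $V|_{G_{K'}}$, and induction amounts to regarding a $K'$-variety as a $K$-variety. The next lemma is a standard consequence of the theory of complex multiplication.

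\begin{lemma}\label{char}
A crystalline character of $G_K$ whose Frobenius eigenvalue is a Weil number is of geometric origin.
\end{lemma}
\begin{proof}
Choose a Galois CM field $F\subset\overline\Q_p$ that contains the eigenvalue and an imaginary quadratic field split at $p$, and whose closure $F_{\mathfrak p}$ contains $K$. We may assume $K=F_{\mathfrak p}$. Let $\alpha\in F$ be the eigenvalue, of weight $k$. Let $k_g$ be the weights of the character, indexed by the decomposition group of $\mathfrak p$. Admissibility gives $\sum k_g=\ord_{\mathfrak p}\alpha$.

Complex conjugation $c$ fixes no prime above $p$. So we can define integers $k_g$ for all $g\in\Gal(F/\Q)$ with $k_g+k_{cg}=k$ and $\prod_g g(\mathfrak p)^{k_g}=(\alpha)$. There is an algebraic Hecke character $\psi$ of $F$ with this infinity type and with conductor prime to $p$. The quotient $\psi(\mathfrak p)/\alpha$ is a unit all of whose conjugates have absolute value $1$, hence a root of unity. So our character agrees with the $p$-adic realization of $\psi$ on an open subgroup. That realization lies in the Tannakian category generated by CM abelian varieties and Artin motives \cite[Ch. 1]{Sc}.
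\end{proof}

\begin{theorem}\label{main}
Let $K/\Qp$ be finite and unramified. Let $V$ be a crystalline $E$-representation of $G_K$ whose weights lie in an interval of length $h$, with $p\geq8h+15$. Suppose that $\phi^r=\alpha\in E$ on $D(V)$, for some positive multiple $r$ of $[K:\Qp]$. Then $V$ is of geometric origin if and only if $\alpha$ is a Weil $p^r$-number.
\end{theorem}
\begin{proof}
Necessity is well known. By resolution of singularities and alterations \cite{dJ}, it suffices to consider projective varieties with strictly semistable reduction. There the Frobenius eigenvalues are Weil numbers, by the semistable comparison theorem \cite{Ts}, the weight spectral sequence \cite{Mo}, and \cite{KM}.

For sufficiency, put $n=2h+3$, so that $p\geq4n+3$. After a Tate twist the weights lie in $[0,h]$. Replace $K$ by an unramified extension of degree $2f$ over $\Qp$ such that $\phi^{2f}=\alpha'$ is a scalar of integral valuation. By admissibility, $0\leq\ord\alpha'\leq2fh$. So there are integers $k_j\in[1,h+2]$, $j\in\Z/2f$, with sum $nf-\ord\alpha'$. Let $\chi$ be the crystalline character with weights $k_j$ and eigenvalue $-p^{nf}/\alpha'$. Then $V\otimes\chi$ satisfies \eqref{star}.

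By Theorem \ref{curve}, $V\otimes\chi$ is a subquotient of $H^1_{\text{\'et}}(C_{\ovk},L)$. By the Leray spectral sequence, this group is a direct summand of the $n$-th cohomology of a Kummer cover of $C\times_{\mathbb G_m}U^n$. Since $\chi^{-1}$ is of geometric origin by Lemma \ref{char}, so is $V$.
\end{proof}

\subsection{Geometric and constructible representations}
\begin{corollary}
Let $V$ be irreducible and as in Theorem \ref{main}. The following are equivalent:
\begin{enumerate}
\item $V$ is a constituent of an object of $\Rep_{gm}(G_K)\otimes E$;
\item $V$ is a constituent of an object of $\Rep_{Ngm}(G_K)\otimes E$;
\item $V$ is a constituent of an object of $\Rep_{c}(G_K)\otimes E$;
\item $\alpha$ is a Weil $p^r$-number.
\end{enumerate}
\end{corollary}
\begin{proof}
All three categories contain the groups $H^i_{\text{\'et}}(Z_{\ovk},\Qp(r))$, and their objects are successive extensions of subquotients of sums of such groups \cite[4.1, 5.2, 5.3]{DN}.
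\end{proof}

\begin{corollary}
Let $G$ be a semisimple group over $\Qp$, let $b$ be a basic decent element, and let $\mu$ be a cocharacter \cite{RZ}. Let $\varrho$ be a representation of $G$ such that the weights of $\varrho\circ\mu$ lie in an interval of length $h$, with $p\geq8h+15$. Then for every point of the period domain of $(G,b,\mu)$ over a finite unramified extension of $\Qp$, the crystalline representation attached to $\varrho$ is of geometric origin.
\end{corollary}
\begin{proof}
The slope cocharacter is central, hence trivial. So $(b\sigma)^r=\sigma^r$ for some $r>0$, and Theorem \ref{main} applies with $\alpha=1$.
\end{proof}

\begin{remark}
We expect every de Rham representation of a $p$-adic field whose Frobenius is semisimple, with Weil numbers as eigenvalues, to be of geometric origin. We have not proved this. Frobenius is assumed scalar because the forms of Lemma \ref{words} all have the same eigenvalue. The assumptions on $K$ and $p$ enter in Section \ref{s3}. There the obstruction \eqref{rho0} and the output of a node in Lemma \ref{est} both have valuation $a$, so the induction along the tree tolerates no loss at all.
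\end{remark}

\end{document}
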